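# The Word Problem of $\mathbb Z^2*\mathbb Z$ Is Not a Boolean Combination of Context-Free Languages

Claude

*Autonomous unpublished manuscript*

**Abstract.** The word problem of a finitely generated group is the language of words representing the identity. It is context-free only for virtually free groups. Many more groups have a word problem whose complement is context-free, or which is a finite intersection of context-free languages. In 2005, Holt, Rees, Röver and Thomas conjectured that the first of these two classes is not closed under free products, and proposed $\mathbb Z^2*\mathbb Z$ as a witness.

We prove this conjecture. We then show that the word problem of $\mathbb Z^2*\mathbb Z$ is not any Boolean combination of context-free languages, so the second class is not closed under free products either. As an application, we determine the right-angled Artin groups in both classes.

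## 1 Introduction

The *word problem* of a finitely generated group is the set of words, over the generators and their inverses, that represent the identity. By the Muller–Schupp theorem [13], it is context-free exactly when the group is virtually free.

Two extensions of this class have been widely studied. A group is *co-context-free* if the complement of its word problem is context-free [10]. It is *poly-context-free* if its word problem is a finite intersection of context-free languages [6]. Boolean combinations also arise from multipass automata [7]. Both classes are closed under direct products, which raises the same question for free products.

**Example 1.** A word represents the identity of $\mathbb Z^2=\langle a,b\rangle$ iff it does so both after deleting all $a^{\pm1}$ and after deleting all $b^{\pm1}$. Each test is deterministic context-free, so $\mathbb Z^2$ lies in both classes. In $\mathbb Z^2*\mathbb Z=\langle a,b\rangle*\langle t\rangle$ this splitting fails. The commutator of $a$ and $tbt^{-1}$ passes both tests, but it is not the identity.

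The example excludes only one construction. Holt, Rees, Röver and Thomas [10] conjectured that $\mathbb Z^2*\mathbb Z$ is not co-context-free. The description of poly-context-free groups proposed by Brough [6] predicts that it is not poly-context-free.

The closest earlier result is due to Bleak and Salazar-Díaz [4], who proved that $\mathbb Z^2*\mathbb Z$ does not embed in Thompson's group $V$. The group $V$ is co-context-free [12], and Lehnert's conjecture asserts that it contains every co-context-free group [3]. Their theorem therefore settles the first question conditionally on Lehnert's conjecture. For recent work on co-context-free groups and $V$, see [2, 11]. To our knowledge, neither question had an unconditional answer.

Our approach has a parallel in counter nets. Almagor, Avni, Sinclair-Banks and Yeshurun [1] exhibit a two-counter net whose language is not an intersection of one-counter net languages. They build a word from segments whose lengths are chosen successively, so that each segment must contain a cycle. They sort the runs into three forms, use more segments than the automata can control, and pump by a common period.

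Following them, we seek in Section 5 one pumped word for several languages at once. We work with grammars, where pumping a segment multiplies the word by a group element. To combine these elements we adapt the commutator argument of [4]. Earlier negative results [5, 6, 10] use the semilinearity of a bounded sublanguage. Here the segments are built from the grammar itself.

In Section 4 we prove that $\mathbb Z^2*\mathbb Z$ is not co-context-free (Theorem 1). In Section 5 we extend this to all Boolean combinations (Theorem 2). Section 6 treats other groups, and Section 7 discusses what remains open.

## 2 Preliminaries

Let $G=Z*\langle t\rangle$, where $Z=\langle a,b\rangle\cong\mathbb Z^2$. Let $X=\{a,\bar a,b,\bar b,t,\bar t\}$, and let $\pi:X^*\to G$ map a word to its *value*. A word is *trivial* if its value is $1$. The formal inverse of $w$ is $\bar w$, and $[g,h]=g^{-1}h^{-1}gh$. By the normal form theorem for free products, $G$ is torsion-free and has the following property.

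**(F)** If $h\notin Z$ and $\zeta\in Z\setminus\{1\}$, then $h\zeta h^{-1}\notin Z$, and $a$ and $h\zeta h^{-1}$ freely generate a free group.

Grammars are in Chomsky normal form, and $\mathcal N$ denotes the set of nonterminals. Membership of the empty word plays no role. A *context* is a derivation tree of $A\Rightarrow^*yBy'$, where $y,y'$ are terminal words. We call $y,y'$ its *sides* and the leaf $B$ its *hole*.

A context is a *pump* if $A=B$ and $yy'$ is nonempty. It can then be *inserted* at any node labelled $A$. A pump *occurs* in a tree if it is the part between a node and a descendant, in which case it can be *repeated* or *removed*.

## 3 Decomposable Word Problems

We first name the class that we study and record two elementary facts.

**Definition 1 (Decomposability).** A finitely generated group is *decomposable* if its word problem is a Boolean combination of context-free languages.

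Co-context-free groups and poly-context-free groups are decomposable.

**Proposition 1.** *Decomposability is independent of the generating set and passes to finitely generated subgroups. A finite direct product of finitely generated free groups is both co-context-free and poly-context-free.*

*Proof.* The word problem of a finitely generated subgroup is a preimage of the word problem of the group under a morphism. Such preimages preserve context-freeness and commute with Boolean operations. The word problem of a direct product of free groups is an intersection of deterministic context-free languages, one for each factor. Their complements are context-free too. ∎

## 4 A Free Product That Is Not Co-Context-Free

**Theorem 1.** *The group $\mathbb Z^2*\mathbb Z$ is not co-context-free.*

### 4.1 Overview of the Proof of Theorem 1

Suppose that a grammar generates the nontrivial words. We pad a nontrivial word with trivial *segments* $pz^n\bar p$, and then alter its derivation until the word becomes trivial.

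For a suitable $z$, every derivation lets us give $z^n$ many other values. We call such a set of values *ample*. It has one of three forms, and only finitely many ample sets arise (Section 4.3).

We do not control which form appears in which segment. We therefore find one element $g\ne1$ that can be produced whichever forms appear (Section 4.4). Since $g$ depends on the ample sets of all the segments, the number of segments must not depend on $g$. It will be an absolute constant.

### 4.2 Pumping Arguments in Grammars

We start with a version of Ogden's lemma [14].

**Lemma 1.** *For every grammar, $q\ge2$ and $\ell\ge1$ there is $N$ with the following property. Cut the frontier of a tree or context into at most $\ell$ intervals, called blocks, the hole being a block of its own. If a block $I$ has length at least $N$, then there occurs a pump such that:*

- *one side is nonempty and lies in $I$;*
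- *each nonempty side lies in a single block;*
- *the lengths of both sides are divisible by $q$.*

*Proof.* Walk down from the root, always keeping at least half of the leaves of $I$ that lie below the current node. This path has at least $\log_2N$ nodes with pairwise different numbers of leaves in $I$. Colour a node by its label, the blocks of its first and last leaves, and the indices of these leaves modulo $q$. If $\log_2N>|\mathcal N|\ell^2q^2$, two of the nodes have the same colour. The part between them is the required pump. ∎

We call this a *pump for $I$*. As $q\ge2$, it avoids all blocks of length one. The next lemma lets us keep the number of blocks bounded.

**Lemma 2.** *Suppose that at least $k\ge1$ terminal leaves of a context are marked. Then it has a window with between $k$ and $2k$ marked leaves. Here a window is either a subtree avoiding the hole, or the part between the root and a node on the path to the hole.*

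*Proof.* If some subtree avoiding the hole has at least $k$ marked leaves, take a minimal one. Otherwise, follow the path to the hole until $k$ marked leaves have been passed. ∎

### 4.3 Ample Segments

**Definition 2 (Rich Subgroups and Ample Sets).** A subgroup $P\le G$ is *rich* if $P\cap Z$ has finite index in $Z$, and $P\cap hZh^{-1}\neq\{1\}$ for every $h\in G$. A set $M\subseteq G$ containing $1$ is *ample* if, for some $d\ge1$, it has one of the following forms.

- **Form $0$:** $\langle a^d\rangle\subseteq M$.
- **Form $+$:** there is a subgroup $H$, normalised by $a^d$, such that $H\langle a^d\rangle$ is rich and every $h\in H$ satisfies $a^{dn}ha^{-dn}\in M$ for all large $n$.
- **Form $-$:** the same holds with $a^{-dn}ha^{dn}$.

Fix a grammar whose alphabet contains $X$, and a nonempty trivial word $z$. A pump $A\Rightarrow^*yAy'$ is *$z$-periodic* if $|z|$ divides $|y|$ and $|y'|$, and $\lambda y$ and $\rho y'$ are prefixes of $z^\infty$ for some proper prefixes $\lambda,\rho$ of $z$. We call $\lambda,\rho$ the *phases*. An empty side gets the special phase $\bot$, which is read as the empty word in formulas. The *type* of the pump is $\theta=(A,\lambda,\rho)$. There are finitely many types.

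A *variant* of $\theta$ is a derivation $A\Rightarrow^*sAs'$ with $s,s'\in X^*$, in which a side of phase $\bot$ is empty. Its *effect* is the pair $(\pi(\lambda s\bar\lambda),\pi(\rho s'\bar\rho))$. By nesting variants, the effects form a monoid under $(h,h')(k,k')=(hk,k'h')$. Put
$$M_\theta=\{hh'\mid (h,h')\text{ is an effect}\}.$$
If a pump of type $\theta$ occurs in a factor $z^n$, then inserting a variant gives that factor any value in $M_\theta$.

**Lemma 3.** *For every grammar there is a nonempty trivial word $z$ such that $M_\theta$ is ample for the type $\theta$ of every $z$-periodic pump.*

*Proof.* **The word $z$.** Choose $d\ge2$ such that any nonterminal $B$ with $B\Rightarrow^*a^jB\bar a^j$ for some $j\ge1$ also satisfies this for $j=d$, and likewise for $B\Rightarrow^*\bar a^jBa^j$. With $s$ ranging over $X^*$ and $m\geq 0$ over multiples of $d$, define
$$\Delta_B^+=\{\pi(s)a^{-m}\mid B\Rightarrow^*sB\bar a^m\},\qquad \Delta_B^-=\{a^{-m}\pi(s)\mid B\Rightarrow^*\bar a^mBs\}.$$
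Let $E_B^\pm$ be the set of $h$ such that $a^{\pm dj}ha^{\mp dj}$ and its inverse lie in $\Delta_B^\pm$ for all large $j$. The group $H_B^\pm=\langle E_B^\pm\rangle$ is normalised by $a^d$. Put $P_B^\pm=H_B^\pm\langle a^d\rangle$.

Whenever $P_B^\pm$ meets some $hZh^{-1}$ trivially, fix one such $h$ as its *witness*. Let $h_1,\dots,h_r$ be words, with $h_1$ empty, whose values include $h,ah,\dots,a^{d-1}h$ for every witness $h$. Take $N$ from Lemma 1 for $q=d$ and $\ell=2\max_i|h_i|+8$, and define the *probes*
$$x_i=h_i\,b^Na^N\bar b^N\bar a^N\,\bar h_i .$$
With $K=12|\mathcal N|d+1$, let
$$z=\big(a^n\cdot a^nx_1a^nx_2\cdots x_ra^n\big)^K\ \bar a^{\,nK(r+2)}.$$
The bracketed word is a *round*, and the $K$ rounds form the *ramp*. We cut $z$ into the displayed factors $a^n$ (*ascents*), the final power of $\bar a$ (the *descent*), and the single letters of the probes. The number $\ell_0$ of these blocks does not depend on $n$. Let $n$ be a multiple of $d$ that is large enough for Lemma 1 with $q=d$ and $\ell=12\ell_0+1$.

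Now fix a $z$-periodic pump $A\Rightarrow^*yAy'$ of type $\theta$. By iterating it, assume $|yy'|\ge4|z|$. Assume also that $M_\theta$ does not have Form $0$.

**Step 1: straight pumps are balanced.** The *position* of the point after a prefix $y_1$ of $y$ is $\pi(\lambda y_1)$. Positions in $y'$ are defined using $\rho$. Inserting a word $w$ at position $h$ gives that side the effect $h\pi(w)h^{-1}$. All points of ascents and descents have positions in $\langle a\rangle$.

Call an occurring pump *straight* if each nonempty side begins and ends at positions in $\langle a\rangle$. Let its sides have values $a^i$ and $a^j$. Repeating and removing it give effects in $\langle a\rangle\times\langle a\rangle$ with products $a^{\pm(i+j)}$. So $\langle a^{i+j}\rangle\subseteq M_\theta$, and therefore $i+j=0$.

**Step 2: a pump containing a round.** Take a window with between $4|z|$ and $8|z|$ terminal leaves. It contains a whole ramp and meets at most $12$ copies of $z$. Lemma 1 gives a pump for the first ascent of each round of this ramp. That pump is straight, so its other side has the same length and lies in a descent.

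By the choice of $K$, two of these pumps have the same nonterminal $B$ and use the same descent, and the ends of their top nodes in that descent are congruent modulo $d$. Suppose that this descent is to the right of the ramp.

The two top nodes share a leaf, so one of them, $\nu$, is an ancestor of the other. Between them occurs a pump
$$B\Rightarrow^*sB\bar a^m,\qquad d\mid m. \tag{1}$$
Here $s$ is a factor of the ramp that contains every probe together with its two adjacent ascents. This pump is straight, so $\pi(s)=a^m$. Also $B\Rightarrow^*a^dB\bar a^d$ by the choice of $d$, which gives
$$a^d\Delta_B^+a^{-d}\subseteq\Delta_B^+. \tag{2}$$

**Step 3: $P_B^+$ is rich.** Fix such an occurrence of $x_i$ in $s$. Apply Lemma 1 inside (1) to its two adjacent ascents. By Step 1, both pumps have their other side in $\bar a^m$. Between their top nodes is a context with sides in $a^*x_ia^*$ and $\bar a^*$. Cut its frontier into the four long powers of the probe, the three other powers, the hole, and single letters.

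Take a pump for the block $b^N$. If it changes the exponent sum of $b$, keep it. Otherwise its sides are $b^j$ and $\bar b^j$, and its lower node has frontier in $b^*a^N\bar b^*$. In that case take instead a pump for $a^N$ in this subtree. Let $\zeta\in Z$ be the product of the values of those sides of the chosen pump that lie in the probe. In both cases $\zeta\ne1$. Moreover, if $\zeta\in\langle a\rangle$, then the whole pump lies in the probe.

Let $a^p$ be the value of the part of $s$ before the probe, and put
$$w=a^p\pi(h_i)\,\zeta\,\pi(h_i)^{-1}a^{-p}.$$
Repeating and removing the chosen pump inside (1) show that $\Delta_B^+$ contains
$$f=a^{j}wa^{j'}\qquad\text{and}\qquad a^{-j}w^{-1}a^{-j'}$$
for some multiples $j,j'$ of $d$. The second element is conjugate to $f^{-1}$ by a power of $a^d$. By (2), $f\in E_B^+$, and so $w\in P_B^+$.

The residue of $p$ modulo $d$ is the same for all probes. If $P_B^+$ had a witness $h$, we could choose $i$ with $a^p\pi(h_i)\in\langle a^d\rangle h$. Then $h\zeta h^{-1}\in P_B^+$, which is impossible. So $P_B^+$ meets every conjugate of $Z$ nontrivially.

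For $i=1$ we have $w=\zeta$. If $\zeta\in\langle a\rangle$, then repeating and removing the pump give one side the effects $\zeta^{\pm1}$ and leave the other side unchanged. This would give Form $0$. Hence $\zeta\notin\langle a\rangle$, and $\langle a^d,\zeta\rangle\le P_B^+$ has finite index in $Z$.

**Step 4: $M_\theta$ has Form $+$.** Let $a^k$ be the position of the left end of $\nu$. Given $\delta=\pi(s_1)a^{-m_1}\in\Delta_B^+$, insert $B\Rightarrow^*s_1B\bar a^{m_1}$ at $\nu$.

If both ends of $\nu$ lie in the same one of $y,y'$, that side gets the effect $a^k\delta a^{-k}$ and the other side is unchanged.

Otherwise the effect is $(a^k\pi(s_1)a^{-k},a^{-m_1})$. In this case, removing the pump for an ascent that was found at $\nu$ in Step 2 gives an effect $(a^{-j},a^j)$, where $j$ is a positive multiple of $d$. Inserting $B\Rightarrow^*a^dB\bar a^d$ gives $(a^d,a^{-d})$. So $(a^{-m_1},a^{m_1})$ is an effect, and hence so is $(a^k\delta a^{-k},1)$.

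In either case $M_\theta$ contains all products of elements of $a^k\Delta_B^+a^{-k}$. It therefore has Form $+$, with $H=a^kH_B^+a^{-k}$.

If the descent in Step 2 is to the left of the ramp, then (1) becomes $B\Rightarrow^*\bar a^mBs$, and (2) becomes $a^{-d}\Delta_B^-a^d\subseteq\Delta_B^-$. Steps 3 and 4 apply with the two sides exchanged, and give Form $-$. ∎

To treat several segments, we replace them one at a time by letters recording their types.

**Lemma 4.** *Let $L\subseteq\Sigma^*$ be context-free, with $X\subseteq\Sigma$. Fix a grammar for $L$, the word $z$ of Lemma 3, and the set $\Theta$ of types, regarded as new letters. There is a context-free $L'\subseteq\Sigma^*\Theta\Sigma^*$ such that:*

*(a) If a derivation of $xz^nx'\in L$ has a pump whose nonempty sides lie in $z^n$ and have lengths divisible by $|z|$, then $x\theta x'\in L'$ for some $\theta$.*

*(b) If $x\theta x'\in L'$ and $h\in M_\theta$, then $xwx'\in L$ for some $w\in X^*$ of value $h$.*

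*Proof.* Let $\theta=(A,\lambda,\rho)$. Consider the words of $L$ with brackets around the frontier of one node labelled $A$, omitting the bracket on a side of phase $\bot$. They form a context-free language. Replace by $\theta$ a factor that is a power of $z$ and contains all the brackets, at the phases prescribed by $\theta$. This is a rational transduction, so its image is context-free. Let $L'$ be the union of these images. Then (a) is immediate, and (b) follows by inserting a variant at the bracketed node. ∎

### 4.4 Combining Ample Sets

The next two proofs adapt ideas of Bleak and Salazar-Díaz [4]. Rich subgroups take the role of the stabilisers of attracting and repelling points in their argument.

Let $F$ be the free group on $e,c$, and write $c_i=e^ice^{-i}$. Define
$$D_0=\{1,e^{\pm1}\},\qquad D_+=\{1,c_1^{\pm1},\dots,c_5^{\pm1}\},\qquad D_-=\{1,c_{-1}^{\pm1},\dots,c_{-5}^{\pm1}\}.$$

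**Lemma 5.** *Given finitely many ample sets, each with a specified form, there is an injective homomorphism $\psi:F\to G$ such that each of them of Form $\chi$ contains $\psi(D_\chi)$.*

*Proof.* Let $P_i=H_i\langle a^{d_i}\rangle$, for $1\le i\le k$, be the rich subgroups of the sets of Form $\pm$. Let $d$ be a common multiple of the periods of all the sets. The group $Z_0=Z\cap P_1\cap\dots\cap P_k$ has finite index in $Z$.

Put $h_0=tat^{-1}$. Given $h_{j-1}$, richness provides $\zeta_j\in Z\setminus\{1\}$ with $h_j=h_{j-1}\zeta_jh_{j-1}^{-1}\in P_j$. Passing to a power, we take $\zeta_j\in Z_0$. By induction, $h_j\in P_1\cap\dots\cap P_j$. By (F), $h_j\notin Z$, and $a,h_j$ freely generate a free group.

Each $P_i/H_i$ is cyclic, so $\gamma=[h_k,a^d]$ lies in every $H_i$. Set $\psi(c)=\gamma$ and $\psi(e)=a^{dn}$. For large $n$ the required inclusions hold by Definition 2. The two images are non-commuting elements of a free group, so $\psi$ is injective. ∎

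**Lemma 6.** *There are $\omega\in F\setminus\{1\}$ and $p_1,\dots,p_\sigma\in F$ with the following property. For all $\chi_1,\dots,\chi_\sigma\in\{0,+,-\}$, both $\omega$ and $\omega^{-1}$ can be written as $\prod_{j=1}^\sigma p_jf_jp_j^{-1}$ with $f_j\in D_{\chi_j}$.*

*Proof.* Let $\alpha=c_2c_0^{-1}$, $\beta=c_6c_4^{-1}$ and $\omega=[\alpha,\beta]^3$. The $c_i$ are a free basis of the group they generate, so $\omega\ne1$.

Given a colouring $\chi:F\to\{0,+,-\}$, let $H$ be generated by all the sets $pD_{\chi(p)}p^{-1}$. We show that $\omega$ acts trivially on the right cosets of $H$. The coset $Hp$ is fixed by $D_{\chi(p)}$. Let $\Phi$ be the set of cosets fixed by $e$.

A coset $x\notin\Phi$ is moved by at most one of $c_0,c_2,c_4,c_6$. Indeed, suppose that it is moved by two of them, $c_i$ and $c_j$, with $i<j$. Then $xe^{i+1}$ is moved by $e$, by $c_{-1}$ and by $c_{j-i-1}$, which no colour allows.

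If $x,xc\in\Phi$, then $xc_i=xc$ for all $i$, so $\alpha$ and $\beta$ fix $x$. Let $\Psi=\{x\in\Phi\mid xc\notin\Phi\}$. For $x\in\Psi$, the coset $xc_i$ lies outside $\Phi$ and is moved by $c_i$. By the previous paragraph, $x\alpha=xc_2$ and $x\beta=xc_6$. Thus the supports of $\alpha$ and $\beta$ intersect exactly in $\Psi$, and both elements map $\Psi$ off itself.

It follows that $[\alpha,\beta]$ acts by the cycles $x\mapsto x\beta\mapsto x\alpha\mapsto x$ for $x\in\Psi$, and fixes all other cosets. Hence $\omega\in H$.

An expression of $\omega$ in the generators of $H$ depends on finitely many values of $\chi$. By compactness of $\{0,+,-\}^F$, there are a finite set $F_0$ and a number $l$ such that every $\chi$ admits an expression with $l$ factors and conjugators in $F_0$. The same then holds for $\omega^{-1}$. Let $p_1,\dots,p_\sigma$ consist of $3^{|F_0|}l$ consecutive listings of $F_0$. Some $l$ of the listings are coloured alike. Take one factor from each of these, and put $f_j=1$ elsewhere. ∎

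### 4.5 Proof of Theorem 1

We prove a stronger statement, which we use again in Section 5.

**Proposition 2.** *Let $L\subseteq\Sigma^*$ be context-free, with $X\subseteq\Sigma$. There is $g\in G\setminus\{1\}$ such that, for all $q\ge2$ and $\ell$, some trivial word $y$ has the following property. If $xyx'\in L$, and $x,x'$ are cut into at most $\ell$ blocks altogether, then one of the following holds.*

*(i) There are $y^+,y^-\in X^*$ with $\pi(y^\pm)=g^{\pm1}$ and $xy^\pm x'\in L$.*

*(ii) Some block has a nonempty factor, of length divisible by $q$, such that both doubling it and deleting it give words of $L$, after replacing $y$ by suitable trivial words.*

*Proof.* Put $L_0=L$. For $j=1,\dots,\sigma$, apply Lemma 4 to $L_{j-1}$ to obtain $z_j$, $\Theta_j$ and $L_j=L_{j-1}'$. Apply Lemma 5 to all the sets $M_\theta$ with $\theta\in\bigcup_j\Theta_j$, and put $g=\psi(\omega)$. Choose words $w_j$ of value $\psi(p_j)$, and let
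$$y=w_1z_1^{n_1}\bar w_1\cdots w_\sigma z_\sigma^{n_\sigma}\bar w_\sigma .$$

Suppose that the first $j-1$ powers have been replaced by type letters, giving a word of $L_{j-1}$. Cut this word into the given blocks of $x,x'$, the block $z_j^{n_j}$, and single letters. The number of blocks does not depend on $n_1,\dots,n_j$. We can therefore choose $n_\sigma,\dots,n_1$, in this order, so that Lemma 1 with modulus $q|z_j|$ gives a pump for $z_j^{n_j}$ at every stage.

Suppose that this pump has a nonempty side in $x$ or $x'$. Repeat or remove it, and turn the type letters back into trivial words by Lemma 4(b). This gives (ii). Otherwise, Lemma 4(a) replaces $z_j^{n_j}$ by a letter $\theta_j$, and we continue in $L_j$.

If all $\sigma$ powers are replaced, let $\chi_j$ be the form of $M_{\theta_j}$, and take the $f_j$ of Lemma 6. By Lemma 4(b), replace $\theta_\sigma,\dots,\theta_1$ in turn by words of values $\psi(f_\sigma),\dots,\psi(f_1)$. This gives (i). ∎

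Now suppose that the language $L$ of nontrivial words is context-free. Let $x$ be a word of value $g^{-1}$, cut into single letters, and let $x'$ be empty. Then $xy\in L$, and (ii) is impossible. So $L$ contains the trivial word $xy^+$. This contradiction proves Theorem 1. ∎

## 5 Boolean Combinations Do Not Suffice

**Theorem 2.** *For any context-free $L_1,\dots,L_k\subseteq X^*$, some trivial word and some nontrivial word belong to exactly the same $L_i$. In particular, $\mathbb Z^2*\mathbb Z$ is not decomposable.*

Proposition 2 alters different derivations into different words, whereas we now need one alteration for all the languages. It will change only the exponent of a final power. We show that a derivation either allows this by pumping, or behaves like a weighted finite automaton whose path can be rerouted.

### 5.1 States and Transitions

Take one grammar that generates the $L_i$ from different start symbols. Regarding nonterminals as letters, the language $\{AyBy'\mid A\Rightarrow^*yBy'\}$ is context-free. Let $g$ be given by Proposition 2 for this language, and let $u$ be a word of value $g$. Put $Y=\pi^{-1}(\langle g\rangle)$, and define the *degree* of $y\in Y$ by $\pi(y)=g^{\deg y}$.

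Consider the sentential forms $p=\lambda A\rho$, where $\lambda$ is a proper prefix of $u$ and $\rho$ is a proper suffix of $\bar u$. Choose $r\ge1$ so that $p\Rightarrow^*u^rp\bar u^r$ whenever $p\Rightarrow^*u^jp\bar u^j$ for some $j\ge1$. Put $U=u^r$. Let $y_0$ be the trivial word of Proposition 2 for $q=2|U|$ and $\ell=5$.

A *state* is a sentential form $p=\lambda A\rho$ with $p\Rightarrow^*Up\bar U$, where now $\lambda$ is a proper prefix of $U$ and $\rho$ is a proper suffix of $\bar U$. A *transition* from $p$ to $p'$ with label $y\in Y$ is a derivation
$$p\Rightarrow^*U^iyU^jp'\bar U^m .$$
Its *margins* are $i,j$, and its *weight* is $\deg y+r(i+j-m)$.

Paths are labelled by sequences over $Y$, and their weights add up. Pumping at the states gives the following *gluing* property. A path labelled $y_1,\dots,y_l$, with margins at most $n/2$, yields a transition labelled $y_1U^n\cdots y_lU^n$ with the same ends, the same weight, and margins at most $n/2$.

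For a nonempty sequence $\eta$, let $R(\eta)$ be the set of pairs of states joined by a path labelled $\eta$. These relations form a finite semigroup $\mathcal S$. Let $f$ be an idempotent in its minimal ideal, so that $f\mathcal Sf$ is a group with identity $f$. If $R(\eta)=f$, then:

**(S1)** For every sequence $\varphi$, some power of $\eta\varphi\eta$ has relation $f$.

**(S2)** If $R(y)\supseteq f$, then $R(\eta y\eta)=f$.

For (S2), put $h=R(\eta y\eta)\supseteq f$ and take $j\ge2$ with $h^j=f$. Then $f\supseteq hf^{j-1}=h$.

The *signature* of $\eta$ is the set of pairs $(p,\varepsilon)$, with $\varepsilon\in\{+,-\}$, such that some cycle at $p$ labelled $\eta$ has nonzero weight of sign $\varepsilon$. By (S1), there are sequences with relation $f$ that have $y_0$ as a term. Among them, fix $\eta=(y_1,\dots,y_l)$ with an inclusion-maximal signature. Fix also one path labelled $\eta$ for each pair in $f$, and one cycle for each element of the signature. Let
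$$v=y_1U^n\cdots y_lU^n,$$
where $n$ is so large that $\deg v>0$, the fixed paths can be glued, and Lemma 1 applies to $U^n$ with $q=2|U|$ and $\ell=8(l+\sum_i|y_i|)+2$. By gluing, the single term $v^j$ satisfies $R(v^j)\supseteq f$ for all $j\ge1$.

The *weight* of a pump is the change of degree caused by inserting it.

**Lemma 7.** *Suppose that a pump of weight $0$ lengthens a power of $v$ on its left side and a power of $\bar u$ on its right side. Then pumps of positive and of negative weight can be inserted at the same node. They keep the left word in $Y$ and the right word in $\bar u^*$.*

*Proof.* Iterate the pump, and take a window with between $3|v|$ and $6|v|$ leaves of the left side. It contains a factor $U^ny_0U^n$ and meets at most $8$ copies of $v$. Cut its frontier into the powers of $U$, the power of $\bar u$, the hole, and single letters. Take pumps for the two powers of $U$ next to $y_0$.

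If one of them has nonzero weight, repeat or remove it. Otherwise both have their right side in the power of $\bar u$. Between their top nodes is then a context $A\Rightarrow^*sy_0s'Bs''$, where $s,s'$ are factors of $U^\infty$ and $s''$ is a factor of $\bar u^\infty$. Apply Proposition 2 with the five blocks $A,s,s',B,s''$. Each of its alternatives lets us both raise and lower the weight. ∎

### 5.2 Proof of Theorem 2

If both $(p,+)$ and $(p,-)$ lie in the signature of $\eta$, let $\alpha_p>0>\beta_p$ be the weights of the two fixed cycles. Let $Q\ge1$ be a common multiple of all the $\alpha_p-\beta_p$. Let $K$ exceed $Q^2$ times the number of states. Consider the sequence
$$(\xi_1,\dots,\xi_m)=\eta\,v^{j_1}\,\eta\ \ \eta\,v^{j_2}\,\eta\ \cdots\ \eta\,v^{j_K}\,\eta,$$
in which each power of $v$ is a single term. Define
$$w(\mathbf k,\delta)=U^{n_0}\xi_1U^{n_1}\cdots\xi_mU^{n_m}\,\bar u^{\,m'} .$$
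Here $\mathbf k\in\mathbb N^s$ lists the exponents $j_1,\dots,j_K,n_0,\dots,n_m$, and $m'$ is chosen so that the degree is $\delta$.

We use the form of Parikh's theorem given by its standard proof [15]. For every grammar there are finitely many trees and finitely many pumps such that every generated word has the same letter counts as a word obtained by inserting these pumps at nodes of one of these trees.

Apply this to each $L_i$, restricted to the above pattern, with each letter annotated by its place in the pattern. We obtain finitely many *schemes*, each a tree with pumps attached to its nodes. Each nonempty side of an attached pump lengthens one of the powers of the pattern, so the pump adds a fixed vector to $(\mathbf k,\delta)$. Every $w(\mathbf k,\delta)\in L_i$ arises from a scheme by choosing multiplicities for its pumps.

Let $D$ be a positive multiple of $Q$ such that $(\mathbf 0,D)$ is an integer combination of any set of these vectors that spans $\mathbb Q^{s+1}$. For multiples $N$ of $Q$, put $\mathbf k_N=(N,N^2,\dots,N^s)$. We claim that, for large $N$, the trivial word $w(\mathbf k_N,0)$ and the nontrivial word $w(\mathbf k_N,D)$ lie in the same $L_i$.

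If not, there are $i$ and $\{\delta,\delta'\}=\{0,D\}$ such that
$$w(\mathbf k_N,\delta)\in L_i\qquad\text{and}\qquad w(\mathbf k_N,\delta')\notin L_i \tag{3}$$
for infinitely many $N$. Passing to a subsequence, assume that the same scheme is always used, and that each multiplicity is constant or tends to infinity. Call the pumps of the second kind *abundant*.

**Case 1: some abundant pump has nonzero weight.** No affine hyperplane contains infinitely many $\mathbf k_N$. So the span of the abundant vectors contains $\mathbb Q^s\times\{0\}$, and in this case it is all of $\mathbb Q^{s+1}$. Hence $(\mathbf 0,\delta'-\delta)$ is an integer combination of them. For large $N$ we can add this combination to the multiplicities, contradicting (3).

**Case 2: all abundant pumps have weight $0$.** Since $U$ and $v$ have positive degree, each abundant pump lengthens one power of $U$ or $v$ on its left side, and the power of $\bar u$ on its right side. Each of the $s$ variable powers has such a pump.

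Insert the pumps with their multiplicities, except that each abundant pump for a power of $U$ is inserted only once. Choose one such pump for each of the $m+1$ powers of $U$. Their top nodes are nested, and by the choice of $r$ they determine states. The derivation thus consists of an initial part, a path labelled $\xi_1,\dots,\xi_m$, and a final part. On a subsequence, the states are independent of $N$. The weights and margins are then independent of $N$ as well.

By the choice of $K$, this path contains a cycle, at some state $p$, with the following properties. Its label $\tau_N$ consists of consecutive groups $\eta v^j\eta$, their number is a positive multiple of $Q$, and its weight $\kappa$ is divisible by $Q$. By (S2), $R(\tau_N)=f$, so $(p,p)\in f$.

Let $T_N$ be the sum of $j+2$ over these groups. Then $Q$ divides $T_N$, and $T_N\to\infty$. By gluing, any succession of $T_N$ fixed cycles at one state gives a cycle labelled $\tau_N$, with the same weight and bounded margins.

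We show that $(p,\varepsilon)$ lies in the signature of $\eta$ for both signs $\varepsilon$. For one fixed $N$, take the pump of sign $\varepsilon$ from Lemma 7. Insert it into our cycle a large multiple of $r$ times. This gives a cycle at $p$ whose weight has sign $\varepsilon$ and arbitrarily large absolute value. By (S1), we obtain such a cycle, of absolute weight greater than $|\kappa|$, whose label $\varphi$ has relation $f$.

For every $N$ in our subsequence, $\tau_N\varphi$ has relation $f$, contains $y_0$, and has $(p,\varepsilon)$ in its signature. For large $N$, this signature also contains that of $\eta$. Indeed, $T_N$ copies of a fixed cycle outweigh a chosen cycle labelled $\varphi$ at the same state, and the latter exists because $R(\varphi)=f$. By maximality, $(p,\varepsilon)$ lies in the signature of $\eta$.

There are therefore cycles at $p$ labelled $\tau_N$ with all the weights $j\alpha_p+(T_N-j)\beta_p$, for $0\le j\le T_N$. These include every multiple of $Q$ between $T_N\beta_p$ and $T_N\alpha_p$. For large $N$, replace our cycle by one of weight $\kappa+\delta'-\delta$. The margins remain bounded, so pumping at the states raises the powers of $U$ to the exponents given by $\mathbf k_N$. We have derived $w(\mathbf k_N,\delta')$, contradicting (3). ∎

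## 6 Free Products and Artin Groups

Proposition 1 extends Theorem 2 to every finitely generated group containing $\mathbb Z^2*\mathbb Z$.

**Corollary 1.** *Let $A,B$ be finitely generated groups, where $A$ contains $\mathbb Z^2$ and $B\ne\{1\}$. Then $A*B$ is not decomposable. In particular, neither the co-context-free nor the poly-context-free groups are closed under free products.*

*Proof.* Take $Z=\langle a,b\rangle\le A$ isomorphic to $\mathbb Z^2$, and $h\in B\setminus\{1\}$. Then $Z$ and $hah^{-1}$ generate $\mathbb Z^2*\mathbb Z$. ∎

The *right-angled Artin group* of a finite graph has one generator per vertex, and its relations say that adjacent generators commute. Corwin and Haymaker [8] determined which of these groups embed in $V$. The same groups appear here.

**Corollary 2.** *For a right-angled Artin group, the following are equivalent: it is co-context-free; it is poly-context-free; it is decomposable; it is a direct product of free groups.*

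*Proof.* If the group is decomposable, no three vertices span exactly one edge, since they would generate $\mathbb Z^2*\mathbb Z$. So being equal or non-adjacent is an equivalence relation on the vertices, and the group is a direct product of free groups. The other implications follow from Proposition 1. ∎

Likewise, the braid groups on at least four strands are not decomposable. In them, the squares of three consecutive standard generators generate $\mathbb Z^2*\mathbb Z$ [9].

## 7 Discussion

We have shown that no finite family of context-free languages determines which words are trivial in $\mathbb Z^2*\mathbb Z$. The proof recovers, from an arbitrary grammar, enough of the dynamics of $V$ to carry out the argument of [4]. It does not construct an embedding in $V$, and so does not settle Lehnert's conjecture.

The commuting generators are essential to our method. They provide the probes of Lemma 3, whose pumps change the value in two mutually inverse ways, and they drive the induction in Lemma 5. We have no replacement for them in groups without a $\mathbb Z^2$ subgroup. In particular, we leave open whether the fundamental groups of closed hyperbolic surfaces are decomposable.

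## References

1. Almagor, S., Avni, G., Sinclair-Banks, H., Yeshurun, A.: Dimension-minimality and primality of counter nets. arXiv preprint (2023); FoSSaCS (2024)
2. Bishop, A., Bodart, C., Issini, L., Perego, D.: Period growth and co-context-free groups. arXiv:2601.13058 (2026)
3. Bleak, C., Matucci, F., Neunhöffer, M.: Embeddings into Thompson's group $V$ and coCF groups. J. London Math. Soc. 94 (2016)
4. Bleak, C., Salazar-Díaz, O.: Free products in R. Thompson's group $V$. Trans. Amer. Math. Soc. 365 (2013)
5. Bondarenko, I.: Quaternionic lattices and poly-context-free word problem. arXiv:2402.07494 (2024)
6. Brough, T.: Groups with poly-context-free word problem. Groups Complex. Cryptol. 6 (2014)
7. Ceccherini-Silberstein, T., Coornaert, M., Fiorenzi, F., Schupp, P.E., Touikan, N.: Multipass automata and group word problems. Theoret. Comput. Sci. 600 (2015)
8. Corwin, N., Haymaker, K.: The graph structure of graph groups that are subgroups of Thompson's group $V$. Internat. J. Algebra Comput. 26 (2016)
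9. Crisp, J., Paris, L.: The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group. Invent. Math. 145 (2001)
10. Holt, D.F., Rees, S., Röver, C.E., Thomas, R.M.: Groups with context-free co-word problem. J. London Math. Soc. 71 (2005)
11. Jaspars, H.: On context-free subgroups and R. Thompson's group $V$. arXiv:2608.01168 (2026)
12. Lehnert, J., Schweitzer, P.: The co-word problem for the Higman–Thompson group is context-free. Bull. London Math. Soc. 39 (2007)
13. Muller, D.E., Schupp, P.E.: Groups, the theory of ends, and context-free languages. J. Comput. System Sci. 26 (1983)
14. Ogden, W.: A helpful result for proving inherent ambiguity. Math. Systems Theory 2 (1968)
15. Parikh, R.J.: On context-free languages. J. ACM 13 (1966)
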